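\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\widetilde{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{A Constant-Factor Approximation for Piercing Rectangles\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give the first constant-factor approximation algorithm for \emph{minimum piercing set} (MPS) for axis-aligned rectangles in the plane. Our results are as follows:
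\begin{itemize}
\item For $n$ rectangles, a Las Vegas algorithm computes an $O(1)$-approximation in $O(n\log^2 n)$ expected time. The algorithms of Agarwal, Har-Peled, Raychaudhury, and Sintos (SODA 2024) and of Bhore and Chan (SODA 2025) have ratio $O(\log\log\OPT)$. Both papers leave open whether a constant ratio is possible in polynomial time.
\item The guarantee holds against the standard linear program. Its integrality gap is therefore constant, and rectangles admit weak $\eps$-nets of the optimal size $O(1/\eps)$. The best previous bounds, by Rao, Eom, and Kim (2026), are larger by a triply logarithmic factor.
\item Under insertions and deletions of rectangles, an $O(1/\delta)$-approximation can be maintained in $O(n^{\delta})$ expected amortized time for any constant $\delta>0$. For boxes in dimension $d\ge3$, the same data structure improves Bhore and Chan's dynamic ratio from $O(\delta^{-d}\log\log\OPT)$ to $O(\delta^{-(d-1)}\log\log\OPT)$.
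\end{itemize}
\end{abstract}

\section{Introduction}

This paper concerns approximation algorithms for piercing axis-aligned rectangles and boxes. Recent work has brought the running time for this problem close to linear and has made the algorithms dynamic, while keeping an approximation ratio that dates from 2010. We reduce the ratio to a constant in the plane, with an algorithm that still runs in near-linear time.

\paragraph{Minimum piercing set (MPS).}
Let $S$ be a set of $n$ boxes in $\R^d$.\footnote{Boxes and rectangles are axis-aligned, and closed unless stated otherwise. The dimension $d$ is a constant. The notation $\OO$ suppresses factors polylogarithmic in $n$, and logarithms inside $O(\cdot)$ are taken to be at least 1.} A set of points \emph{pierces} $S$ if it meets every box. MPS asks for such a set of the minimum size $\OPT=\OPT(S)$. The problem is NP-hard already for unit squares~\cite{FPT81}. Approximation schemes exist for fat objects~\cite{HM85,Chan03} and for rectangles of unit height~\cite{CM05}.

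For general boxes, the best ratios come from the linear program (LP)
\[
\LP(S)\ =\ \min\Big\{\sum_p \mu_p\ :\ \mu\ge0,\ \ \sum_{p\in s}\mu_p\ge1\ \text{ for all } s\in S\Big\},
\]
which has one variable for each cell of the arrangement. Rounding it with the $\eps$-nets of Aronov, Ezra, and Sharir~\cite{AES10}, or with the weak $\eps$-nets of Ezra~\cite{Ezra10}, gives ratio $O(\log\log\OPT)$. Agarwal, Har-Peled, Raychaudhury, and Sintos~\cite{AHRS24} achieved this ratio in $\OO(n^{d/2})$ expected time. Bhore and Chan~\cite[Theorem~2.2]{BC25} achieved ratio $O(\delta^{-d}\log\log\OPT)$ in $O(n^{1+O(\delta)})$ time, and also with $O(n^{O(\delta)})$ amortized time per insertion or deletion.

The $\log\log$ factor cannot be removed by a better choice among the points of the LP solution, since Pach and Tardos~\cite{PT13} proved that strong $\eps$-nets for rectangles may need $\Omega(\frac1\eps\log\log\frac1\eps)$ points. Very recently, Rao, Eom, and Kim~\cite{REK26} got around this obstacle in the plane. They proved the combinatorial bound $\OPT=O(\LP\cdot\log\log\log\LP)$, which to our knowledge is the best one known.

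For the related maximum independent set problem for rectangles, Mitchell~\cite{Mit21} obtained a constant ratio. No such result was known for piercing. Agarwal et al.\ single out a constant ratio as a major open problem, and the planar case heads Bhore and Chan's list of open questions.

\begin{center}
\emph{Can rectangles be pierced with $O(\OPT)$ points in polynomial time, or even in near-linear time?}
\end{center}

\paragraph{Our contributions.}
\begin{itemize}
\item For rectangles in $\R^2$, we compute a piercing set of size $O(\LP(S))\le O(\OPT)$ in $O(n\log^2n)$ expected time (Theorem~\ref{thm:main}). The ratio is an absolute constant and holds on every run.
\item Every finite planar point set has a weak $\eps$-net of size $O(1/\eps)$ for rectangles (Corollary~\ref{cor:net}). The previous bound was $O(\frac1\eps\log\log\log\frac1\eps)$~\cite{REK26}.
\item If at most $\nu$ of the given rectangles are pairwise disjoint, then $O(\nu\log\log\nu)$ points pierce them all (Corollary~\ref{cor:nu}). This removes a factor of $\log\log\log\nu$ from the bound in~\cite{REK26}, and the saving carries over to boxes in every dimension.
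\item We maintain an $O(1/\delta)$-approximation for rectangles with $O(n^{O(\delta)})$ expected amortized update time (Theorem~\ref{thm:dyn}).
\end{itemize}
For $d\ge3$, our only algorithmic gain is a factor of $1/\delta$ in the dynamic ratio, and the $\log\log\OPT$ factor remains. Table~\ref{tab} summarizes the comparison.

\begin{table}[h]
\centering
\begin{tabular}{lllll}
\toprule
 & \multicolumn{2}{l}{Bhore and Chan~\cite[Theorem 2.2]{BC25}} & \multicolumn{2}{l}{This paper}\\
 & ratio & time & ratio & expected time\\
\midrule
static, $d=2$ & $\delta^{-2}\log\log\OPT$ & $n^{1+O(\delta)}$ & $1$ & $n\log^2n$\\
dynamic, $d=2$ & $\delta^{-2}\log\log\OPT$ & $n^{O(\delta)}$ & $\delta^{-1}$ & $n^{O(\delta)}$\\
dynamic, $d\ge3$ & $\delta^{-d}\log\log\OPT$ & $n^{O(\delta)}$ & $\delta^{-(d-1)}\log\log\OPT$ & $n^{O(\delta)}$\\
\bottomrule
\end{tabular}
\caption{Bounds for MPS, up to constant factors. Update times are amortized.}\label{tab}
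\end{table}

\paragraph{Our techniques.}
The static algorithm solves the LP approximately, samples $O(\LP(S))$ points from the solution, discards the pierced rectangles, and repeats. Every round solves a new LP and so draws on new points, which is why the Pach--Tardos bound does not apply. We prove that a round is likely to halve the LP value. The sample sizes then form a geometric series.

This outline is due to Rao, Eom, and Kim~\cite{REK26}. They observed that a point set carries only exponentially many configurations of disjoint bounding boxes, and deduced that a small set of points leaves few \emph{pairwise disjoint} rectangles unpierced. To get from there to the LP value, they invoke the $O(\log\log)$ bound on the integrality gap for independent set. They pay the logarithm of that gap. Whether the gap is constant is open.

Our main new ingredient (Lemma~\ref{lem:cert}) avoids the independent set problem. Suppose that the unpierced rectangles still have a large LP value. We show that some $O(\LP(S))$ of them cover a constant fraction of the weight of the fractional solution and have a union of linear complexity. They may overlap and even cross. Their union can nevertheless be cut into few disjoint rectangles, and a random sample is unlikely to miss any region of this kind.

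To find this subfamily, we give each rectangle of a dual solution an interval of integers, called its \emph{window} (Lemma~\ref{lem:win}). Rectangles whose windows overlap can cross only in a restricted way, and the windows of the rectangles through any one point are well spread. The construction borrows from the interval coloring of Kierstead and Trotter~\cite{KT81}, and from the use of vertical witnesses and of covered top and bottom sides by Chalermsook and Chuzhoy~\cite{CC09} and Chalermsook and Walczak~\cite{CW21}. The coloring in~\cite{CW21} treats logarithmically many scales one at a time and pays for each. Our spreading property holds for windows of all lengths together, so a single second-moment calculation handles every scale.

\paragraph{Notation.}
We write a rectangle as $s=I_s\times J_s$ with $J_s=[y_s^-,y_s^+]$. The \emph{depth} of a point is the number of rectangles containing it. Points of a multiset are counted with multiplicity. A multiset $X$ is a \emph{$K$-fold piercing set} of $S$ if $|X\cap s|\ge K$ for all $s\in S$. In that case $\LP(S)\le|X|/K$. We have $\LP(\emptyset)=0$, and $1\le\LP(S)\le\OPT(S)$ for nonempty $S$.

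\section{From the LP Value to Disjoint Rectangles}\label{sec:struct}

This section proves the structural result behind the analysis. The algorithm never computes any of the objects defined here.

\begin{definition}
A finite set of rectangles is in \emph{general position} if all of them have nonempty interior and no two sides lie on a common line. A point is \emph{generic} if it is not on a line through a side. For distinct rectangles, $s'$ \emph{crosses} $s$ if $I_s\subseteq I_{s'}$ and $J_{s'}\subseteq J_s$. Thus $s'$ is the wider one and $s$ is the taller one.
\end{definition}

\subsection{Windows}

For an interval $W$ of integers, $|W|$ denotes its number of elements.

\begin{lemma}\label{lem:win}
Let $T$ be a set of rectangles in general position with maximum depth at most $\omega$. Every $s\in T$ can be given a nonempty integer interval $W_s\subseteq\{1,\ldots,\omega\}$ and a height $h_s\in J_s$ so that:
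\begin{enumerate}
\item[(i)] if $s'$ crosses $s$ and $W_s\cap W_{s'}\ne\emptyset$, then $h_s\in J_{s'}$;
\item[(ii)] for every generic point $p$ and every integer interval $W$, at most $4|W|$ rectangles $s\in T$ satisfy $p\in s$ and $W_s\subseteq W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma=\{x\}\times[y,y']$ be a vertical segment, possibly a single point. We say that $s$ \emph{spans} $\sigma$ if $x\in I_s$ and $y_s^-<y\le y'<y_s^+$.

We will assign a positive integer \emph{level} $\ell(s)$ to each rectangle. Let $n_k(\sigma)$ be the number of rectangles of level at most $k$ that span $\sigma$, and put
\[
f(\sigma)=\min\{k\ge1:\ n_k(\sigma)<k\},\qquad F_s(J)=\max_{x\in I_s}f(\{x\}\times J)\quad\text{for closed intervals } J\subseteq J_s.
\]
(If the rectangles spanning $\sigma$ are inserted into a linear-probing table, each starting at its level, then $f(\sigma)$ is the first slot left empty.) The levels are defined by
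\[
\ell(s)=F_s(J_s).
\]
A rectangle spanning $\{x\}\times J_s$ is strictly taller than $s$, so this is a valid recursion in order of decreasing height. Once all levels are fixed, $f$ is defined on all vertical segments. It has two properties.
\begin{enumerate}
\item[(a)] If $\sigma'\subseteq\sigma$, then $f(\sigma')\ge f(\sigma)$. Indeed, every rectangle spanning $\sigma$ also spans $\sigma'$.
\item[(b)] If $1\le a\le k=f(\sigma)$, then at most $k-a$ rectangles spanning $\sigma$ have level in $[a,k]$. Indeed, $n_k(\sigma)\le k-1$ and $n_{a-1}(\sigma)\ge a-1$.
\end{enumerate}
Now define
\[
u(s)=\max_{h\in J_s}\ \min\big\{F_s([y_s^-,h]),\ F_s([h,y_s^+])\big\},
\]
and let $h_s$ attain the maximum. By (a), $u(s)\ge\ell(s)$. Each segment in this definition lies in $s$ but is not spanned by $s$. So at most $\omega-1$ rectangles span it, and $u(s)\le\omega$. We set $W_s=\{\ell(s),\ldots,u(s)\}$.

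\medskip
\emph{Proof of (i).} Suppose that $s'$ crosses $s$ and $h_s\notin J_{s'}$. By symmetry and general position, we may assume $J_{s'}\subset(h_s,y_s^+)$. By the choice of $h_s$, there is an $x\in I_s\subseteq I_{s'}$ for which the segment $\sigma=\{x\}\times[h_s,y_s^+]$ has $k:=f(\sigma)\ge u(s)$.

Let $\sigma'=\{x\}\times J_{s'}\subset\sigma$. For $j<k$ we have $n_j(\sigma')\ge n_j(\sigma)\ge j$. Moreover, $s$ has level at most $k$, and it spans $\sigma'$ but not $\sigma$. Hence $n_k(\sigma')\ge n_{k-1}(\sigma)+1\ge k$. It follows that $\ell(s')\ge f(\sigma')>k\ge u(s)$, so the two windows are disjoint.

\medskip
\emph{Proof of (ii).} Let $p=(p_x,p_y)$. For each $s$, fix a \emph{witness} $x_s\in I_s$ with $f(\{x_s\}\times J_s)=\ell(s)$. If $p\in s$, then by the definition of $u(s)$, at least one of $F_s([y_s^-,p_y])$ and $F_s([p_y,y_s^+])$ is at most $u(s)$. Divide the rectangles containing $p$ into four classes, according to which of these two inequalities holds and to the side of $p_x$ on which $x_s$ lies. Break ties arbitrarily. By symmetry, it suffices to consider a class $Q$ in which every rectangle satisfies
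\[
x_s\ge p_x\qquad\text{and}\qquad F_s([p_y,y_s^+])\le u(s).
\]

For integers $a\ge1$ and $c\ge a-1$, let $Q_{a,c}=\{s\in Q: W_s\subseteq[a,c]\}$. We show $|Q_{a,c}|\le c-a+1$ by induction on $c-a$. This is clear if $Q_{a,c}$ is empty, which includes the case $c=a-1$.

Otherwise, let $r\in Q_{a,c}$ have the lowest top side, and let $r'\in Q_{a,c}$ have the leftmost witness. (Possibly $r=r'$.) Put
\[
\sigma=\{x_{r'}\}\times[p_y,y_r^+],\qquad k=f(\sigma).
\]
Every $s\in Q_{a,c}$ has $p_x\le x_{r'}\le x_s$, and so $x_{r'}\in I_s$. Since $p$ is generic and $r$ has the lowest top side, every member of $Q_{a,c}$ other than $r$ spans $\sigma$. Since $x_{r'}\in I_r$, we have $k\le F_r([p_y,y_r^+])\le u(r)\le c$. Since $\sigma\subseteq\{x_{r'}\}\times J_{r'}$, property (a) gives $k\ge\ell(r')\ge a$.

By (b), at most $k-a+1$ members of $Q_{a,c}$ have level at most $k$, where the extra 1 accounts for $r$. All other members belong to $Q_{k+1,c}$, which has at most $c-k$ elements by induction. The total is at most $c-a+1$.
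\end{proof}

\subsection{Decomposing a Union}

By property (i), rectangles whose windows share an element satisfy the hypothesis of the next lemma.

\begin{lemma}\label{lem:union}
Let $G$ be a set of rectangles in general position. Suppose each $s\in G$ has a height $h_s$ such that $h_s\in J_{s'}$ whenever $s'\in G$ crosses $s$. Then there are at most $5|G|$ pairwise disjoint open rectangles that lie in $\bigcup G$ and cover all generic points of $\bigcup G$.
\end{lemma}

\begin{proof}
The lines through the horizontal sides cut the plane into strips. Inside a strip, the horizontal cross-section of $\bigcup G$ is a fixed union of disjoint closed intervals, which we call \emph{components}. For each maximal run of consecutive strips in which an interval $I$ is a component, take the open rectangle above the interior of $I$ that extends through the run. These \emph{pieces} are disjoint, lie in $\bigcup G$, and cover its generic points.

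We count the pieces by sweeping upward and recording where they start. At a bottom side, at most one piece starts. At the top side of a rectangle $r$, every new component meets $I_r$. At most two of them contain an endpoint of $I_r$, and the rest lie in the interior of $I_r$. Charge each of the latter to the rectangle $s$ whose left side supplies the left endpoint of the component. Then $I_s\subset I_r$ and $y_s^-<y_r^+<y_s^+$. Moreover, just above height $y_r^+$, the left side of $s$ lies in no other rectangle.

Suppose that $s$ is charged three times, at the top sides of $r_1,r_2,r_3$ in this order. Let $i\in\{2,3\}$. The interval $I_{r_i}$ contains $I_s$, and the left side of $s$ is uncovered just above the top of $r_{i-1}$. Therefore $y_{r_i}^->y_{r_{i-1}}^+$. It follows that $J_{r_2}$ and $J_{r_3}$ are disjoint subintervals of $J_s$. But then $r_2$ and $r_3$ both cross $s$, so both intervals contain $h_s$, a contradiction.

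Each rectangle is thus charged at most twice, and there are at most $|G|+2|G|+2|G|$ pieces.
\end{proof}

\subsection{Certifying a Large LP Value}

Sampling from the windows now gives the key lemma.

\begin{lemma}\label{lem:cert}
Let $X$ be a $K$-fold piercing set of a set $S$ of rectangles, and let $z=|X|/K$. There is a union $U$ of at most $20z$ pairwise disjoint open rectangles such that every point of $X\cap U$ lies in a rectangle of $S$, and
\[
|X\cap U|\ \ge\ K\cdot\LP(S)/96.
\]
\end{lemma}

\begin{proof}
Assume $S\neq\emptyset$ and write $L=\LP(S)$. By LP duality, there are rational weights $\lambda_s\ge0$ with $\sum_s\lambda_s=L$ and $\sum_{s\ni p}\lambda_s\le1$ for every $p\in\R^2$. Let $\omega$ be a common denominator, and let $T$ consist of $\omega\lambda_s$ copies of each $s$. Then $|T|=\omega L$, and $T$ has maximum depth at most $\omega$.

Push all sides outward by tiny distinct amounts, so that $T$ is in general position and all points of $X$ are generic. If the amounts are small enough, each copy contains the same points of $X$ as before, and disjoint copies stay disjoint. The maximum depth does not grow, because pairwise intersecting rectangles have a common point.

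Apply Lemma~\ref{lem:win} to $T$. Choose $\theta\in\{1,\ldots,\omega\}$ uniformly at random. Then put each $s\in T$ with $\theta\in W_s$ into a set $G$, independently with probability $1/(24|W_s|)$. For every $s\in T$,
\[
\Pr[s\in G]=\frac1{24\omega},\qquad\text{so}\qquad \Ex|G|=\frac L{24}.
\]
For distinct $s,s'\in T$,
\[
\Pr[s,s'\in G]=\frac{|W_s\cap W_{s'}|}{24^2\,\omega\,|W_s|\,|W_{s'}|}\le\frac1{24^2\,\omega\,|W_s|},
\]
and this probability is zero if the windows are disjoint.

Fix $p\in X$, and let $D(p)$ be its depth in $T$. Assign each pair of rectangles containing $p$ to a member $s$ of the pair with the longer window. The windows that meet $W_s$ and are no longer than $W_s$ all lie in one interval of at most $3|W_s|$ integers. By Lemma~\ref{lem:win}(ii), at most $12|W_s|$ pairs of nonzero probability are assigned to $s$. The second Bonferroni inequality gives
\[
\Pr\Big[p\in\bigcup G\Big]\ \ge\ \frac{D(p)}{24\omega}-\frac{12\,D(p)}{24^2\omega}\ =\ \frac{D(p)}{48\omega}.
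\]

Let $M=|X\cap\bigcup G|$. As $\sum_{p\in X}D(p)\ge K|T|=K\omega L$, we get $\Ex M\ge KL/48$. Hence $\Ex[M-K|G|/4]\ge KL/96$, and we may fix an outcome with
\[
M\ \ge\ KL/96+K|G|/4.
\]
Since $M\le|X|=Kz$, this outcome has $|G|\le4z$. All windows of $G$ contain $\theta$, so Lemma~\ref{lem:union} applies by Lemma~\ref{lem:win}(i). It yields at most $20z$ disjoint open rectangles whose union $U$ satisfies $X\cap U=X\cap\bigcup G$.
\end{proof}

\section{Static MPS for Rectangles}

We now describe the two steps of a round, solving the LP and sampling, and then assemble the algorithm.

\subsection{Solving the LP by Multiplicative Weights}

A constant-factor solution to the LP is enough for us. The method below is standard, and related geometric implementations appear in~\cite{AP20,CHQ20,AHRS24}. We include a proof to obtain the stated running time.

\begin{lemma}\label{lem:lp}
Let $S$ be a set of $n\ge1$ rectangles, and let $K$ be a positive integer with $\log_2n\le K=O(\log n)$. In $O(n\log^2n)$ time, we can compute a $K$-fold piercing set $X$ of $S$ with $|X|\le7K\cdot\LP(S)$ and $|X|\le Kn$.
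\end{lemma}

\begin{proof}
Start with $X=\emptyset$. A rectangle $s$ is \emph{alive} while $|X\cap s|<K$. Its weight $w_s$ is $2^{-|X\cap s|}$ while it is alive, and $0$ afterwards. Let $w(p)=\sum_{s\ni p}w_s$ and $\Phi=\sum_sw_s$.

Run one phase for each power of two $t$, from $2^{\lfloor\log_2n\rfloor}$ down to $2^{1-K}$. In phase $t$, as long as some point $p$ has $w(p)\ge t$, add $p$ to $X$. After the last phase no rectangle is alive, since a live rectangle has weight at least $2^{1-K}$. Every added point lies in a live rectangle, so $|X|\le Kn$.

Weights never increase, so $w(p)<2t$ for all $p$ throughout phase $t$. If $\mu$ is an optimal LP solution, then $\Phi\le\sum_p\mu_pw(p)\le2t\cdot\LP(S)$. Each added point therefore lowers $\Phi$ by at least $t/2\ge\Phi/(4\LP(S))$. Initially $\Phi=n\le2^K$, and $\Phi\ge2^{-K}$ before the last point is added. Thus
\[
|X|\le1+4\LP(S)\cdot2K\ln2\le7K\cdot\LP(S).
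\]

A phase is implemented by one left-to-right sweep. We keep $w$ along the sweep line in a segment tree, which supports adding a value to a range and finding a maximum in $O(\log n)$ time. At each $x$-coordinate of a side, we insert the rectangles that begin there, add maximum points to $X$ until the maximum is below $t$, and then delete the rectangles that end there. Points behind the sweep line never regain weight, so one sweep completes the phase.

The live rectangles containing a new point are reported from a dynamic interval tree, and each is updated in $O(\log n)$ time. A rectangle is reported $K$ times in the whole run. All weights have $O(\log n)$ bits. The $O(\log n)$ sweeps and the $Kn$ weight changes take $O(n\log^2n)$ time in total.
\end{proof}

\subsection{Reducing the LP Value by Sampling}

We need to count the regions that Lemma~\ref{lem:cert} can produce. A count of the same kind is used in~\cite{REK26}. We derive ours from a classical theorem.

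\begin{fact}[Ajtai, Chv\'atal, Newborn, and Szemer\'edi~\cite{ACNS82}]\label{fact:acns}
There is a constant $A\ge1$ such that any $j$ points in the plane, no three collinear, form the vertex set of at most $A^j$ crossing-free straight-line graphs.
\end{fact}

\begin{lemma}\label{lem:count}
Let $Z$ be a finite multiset of points. As $U$ ranges over the unions of at most $k$ pairwise disjoint open rectangles, $Z\cap U$ takes at most $\sum_{j=0}^{4k}\binom{|Z|}{j}A^j$ different values.
\end{lemma}

\begin{proof}
Replace each rectangle by the bounding box of the points of $Z$ inside it, and drop it if there are none. The resulting closed boxes are disjoint and contain the same points. Each is the bounding box of at most four elements of $Z$, which we join by a star. This gives a graph on at most $4k$ elements whose connected components determine the boxes, and hence $Z\cap U$.

To draw these graphs, perturb the elements of $Z$ once so that they are distinct and no three are collinear. Move each by less than a third of the smallest positive distance between bounding boxes of subsets of $Z$. Stars from different boxes then remain disjoint, so all the graphs are crossing-free. Now choose the vertex set and apply Fact~\ref{fact:acns}.
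\end{proof}

Fix an integer constant $C$ so large that
\begin{equation}\label{eq:C}
e\,(2AC)^{80}\,2^{-C/2688}\le1/16.
\end{equation}
In particular, $C\ge4\cdot2688=8\cdot1344$.

\begin{lemma}\label{lem:sample}
Let $X$ be a $K$-fold piercing set of a nonempty set $S$ of rectangles, with $K\ge2C$, and let $z=|X|/K$. Form $N$ by taking each element of $X$ independently with probability $q=C/K$. Let $S'$ be the set of rectangles of $S$ that contain no point of $N$. Then
\[
\Pr[\LP(S')>z/14]\le1/8.
\]
\end{lemma}

\begin{proof}
Note that $z\ge1$. Call a union of at most $20z$ pairwise disjoint open rectangles a \emph{region}, and let $m=Kz/1344$. Let $E$ be the event that some region $U$ has $N\cap U=\emptyset$ and $|X\cap U|\ge m$.

Suppose that $\LP(S')>z/14$. Lemma~\ref{lem:cert}, applied to $S'$ and $X$, gives a region $U$ with $|X\cap U|\ge Kz/(14\cdot96)=m$. Every point of $X\cap U$ lies in a rectangle of $S'$ and so is not in $N$. Thus $E$ occurs, and it suffices to bound $\Pr[E]$.

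We use double sampling, as in the proof of the $\eps$-net theorem~\cite{HW87}. Generate $N$ in two steps. First take each element of $X$ into $Z$ with probability $2q$. Then take each element of $Z$ into $N$ with probability $1/2$. Let $E'$ be the event that some region $U$ has $N\cap U=\emptyset$ and $|Z\cap U|\ge qm/2$.

Condition on an $N$ for which $E$ holds, and fix a region $U$ that shows this. The elements of $X\setminus N$ belong to $Z$ independently with probability $q/(1-q)\ge q$. So $|Z\cap U|$ is binomial with mean at least $qm=Cz/1344\ge8$. By Chebyshev's inequality, it is at least half its mean with probability at least $1/2$. Hence $\Pr[E]\le2\Pr[E']$.

Next condition on $Z$. A fixed collection of at least $qm/2$ elements of $Z$ avoids $N$ with probability at most $2^{-qm/2}=2^{-Cz/2688}$. We take a union bound using Lemma~\ref{lem:count} and then average over $Z$. Since $\Ex\binom{|Z|}j=\binom{|X|}j(2q)^j\le(2Cz)^j/j!$, we obtain
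\[
\Pr[E']\ \le\ 2^{-Cz/2688}\sum_{0\le j\le80z}\frac{(2ACz)^j}{j!}\ \le\ \Big(e\,(2AC)^{80}\,2^{-C/2688}\Big)^z\ \le\ \frac1{16},
\]
by~\eqref{eq:C} and $z\ge1$.
\end{proof}

\subsection{The Algorithm}

Iterating Lemmas~\ref{lem:lp} and~\ref{lem:sample} gives our main result.

\begin{theorem}\label{thm:main}
Given a set $S$ of $n$ axis-aligned rectangles in $\R^2$, we can compute a piercing set of size $O(\LP(S))$, and hence an $O(1)$-approximation to the minimum piercing set, by a Las Vegas algorithm in $O(n\log^2n)$ expected time.
\end{theorem}

\begin{proof}
For a nonempty $R\subseteq S$, put $K(R)=\lceil\log_2|R|\rceil+2C$. Let $X(R)$ be the $K(R)$-fold piercing set computed by Lemma~\ref{lem:lp}, and let $z(R)=|X(R)|/K(R)$. Set $z(\emptyset)=0$. Then
\[
\LP(R)\le z(R)\le7\LP(R).
\]
Starting from $R=S$ and $P=\emptyset$, repeat the following \emph{trial} until $R$ is empty, and then output $P$:
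\begin{enumerate}
\item Form $N$ by taking each element of $X(R)$ independently with probability $C/K(R)$.
\item Find the set $R'$ of rectangles of $R$ not pierced by $N$, and compute $z(R')$.
\item If $|N|\le4Cz(R)$, $|R'|\le|R|/2$, and $z(R')\le z(R)/2$, then \emph{accept}: add $N$ to $P$ and replace $R$ by $R'$. Otherwise discard $N$.
\end{enumerate}

A rectangle leaves $R$ only when it is pierced, so $P$ pierces $S$. Each accepted trial at least halves $z(R)$, so
\[
|P|\ \le\ 4C\,z(S)\,(1+\tfrac12+\tfrac14+\cdots)\ \le\ 56C\cdot\LP(S).
\]

We next bound the probability that a trial is rejected. Since $\Ex|N|=Cz(R)$, the first test fails with probability at most $1/4$ by Markov's inequality. A rectangle of $R$ is missed by $N$ with probability at most $(1-C/K(R))^{K(R)}\le e^{-C}$, so the second test fails with probability at most $2e^{-C}\le1/8$. If the third test fails, then $\LP(R')\ge z(R')/7>z(R)/14$, which has probability at most $1/8$ by Lemma~\ref{lem:sample}. A trial is therefore accepted with probability at least $1/2$.

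We have $|N|\le|X(R)|=O(|R|\log|R|)$, so a plane sweep finds $R'$ in $O(|R|\log^2|R|)$ time. By Lemma~\ref{lem:lp}, the same bound holds for the whole trial. Each accepted trial at least halves $|R|$, so the total expected time is $O(n\log^2n)$.
\end{proof}

\begin{remark}
The constant $56C$ is very large, and we have made no effort to reduce it. Randomness is needed only to produce the points. The proof shows that $z(S)/7\le\OPT\le8Cz(S)$, so the \emph{value} $\OPT$ can be approximated within a constant factor deterministically in $O(n\log^2n)$ time.
\end{remark}

\subsection{Combinatorial Consequences}

\begin{corollary}\label{cor:net}
For every nonempty finite set $P\subset\R^2$ and every $\eps\in(0,1]$, there is a set of $O(1/\eps)$ points that meets every axis-aligned rectangle containing at least $\eps|P|$ points of $P$.
\end{corollary}

\begin{proof}
Let $S$ consist of the bounding boxes of all subsets of $P$ with at least $\eps|P|$ points. Every rectangle in the statement contains a member of $S$. Placing weight $1/(\eps|P|)$ on each point of $P$ shows that $\LP(S)\le1/\eps$. Apply Theorem~\ref{thm:main}.
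\end{proof}

The bound is tight, as one sees by taking $P$ on a line.

\begin{corollary}\label{cor:nu}
Let $d\ge2$, and let $S$ be a finite set of boxes in $\R^d$ whose largest pairwise disjoint subset has size $\nu$. Then $\OPT(S)=O(\nu\log^{d-2}\nu\,\log\log\nu)$.
\end{corollary}

\begin{proof}
For rectangles, it is known that $\LP(S)=O(\nu\log\log\nu)$ (Correa et al.~\cite{CFPS15}; see~\cite[Theorem~2.1]{REK26} for this formulation). Theorem~\ref{thm:main} then settles $d=2$.

For $d>2$ we use the usual halving argument (see~\cite{Kar91,REK26}). Let $t$ be the smallest value such that more than $\nu/2$ disjoint boxes lie in the halfspace $x_d\le t$. The boxes meeting the hyperplane $x_d=t$ form a $(d-1)$-dimensional instance. The boxes strictly on its two sides form two instances whose values of $\nu$ are at most $\nu/2$ each and sum to at most $\nu$. Recursing on these costs a factor of $O(\log\nu)$ per dimension.
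\end{proof}

\section{Dynamic MPS for Rectangles and Boxes}

Bhore and Chan's data structure uses a static algorithm as a black box~\cite[Remark~2.4]{BC25}. With Theorem~\ref{thm:main}, it immediately gives ratio $O(1/\delta^2)$ for rectangles. In this section we save a further factor of $1/\delta$, in every dimension.

The first $j$ stages of their construction, which are nested weight-balanced $b$-ary interval trees, provide the following.

\begin{fact}[{Bhore and Chan~\cite[proof of Theorem~2.2]{BC25}}]\label{fact:bc}
Let $j\le d$ and $b\ge2$. A dynamic set of $n$ boxes in $\R^d$ can be kept partitioned into subsets, arranged in $O((1+\log_bn)^j)$ groups, so that:
\begin{enumerate}
\item[(i)] boxes from different subsets of the same group are disjoint;
\item[(ii)] for each subset and each $k\le j$, there are $O(b)$ hyperplanes orthogonal to the $k$-th axis that stab all boxes of the subset, and these hyperplanes stay fixed until the subset is rebuilt.
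\end{enumerate}
An update takes $\OO(b^{O(1)})$ amortized time and causes an amortized $\OO(b^{O(1)})$ insertions and deletions in the subsets, including those due to rebuilding.
\end{fact}

They use $j=d$. We stop at $j=d-1$ and cut the last axis into slabs in which the optimum is neither too small nor too large. Slabs of this kind have been used for dynamic interval scheduling~\cite{CMR23}.

Let $\alpha=1$ for $d=2$, and $\alpha=\log\log\OPT$ for $d\ge3$. An $O(\alpha)$-approximation can be computed in expected polynomial time, by Theorem~\ref{thm:main} for $d=2$ and by~\cite{AES10,Ezra10,AHRS24} for $d\ge3$.

\begin{lemma}\label{lem:dyn}
For each $k\le d-1$, let $\Gamma_k$ be a fixed set of $O(b)$ hyperplanes orthogonal to the $k$-th axis. Let $S$ be an initially empty dynamic set of boxes, each of which meets a hyperplane of every $\Gamma_k$. We can maintain an $O(\alpha)$-approximation to the minimum piercing set of $S$ in $\OO(b^{O(1)})$ expected amortized time per update.
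\end{lemma}

\begin{proof}
The hyperplanes intersect in $B=O(b^{d-1})$ lines parallel to the last axis, and every box meets one of these lines. We store the boxes, viewed as points of $\R^{2d}$, in a dynamic range tree.

We maintain a set of \emph{cuts}, which are hyperplanes orthogonal to the last axis and divide space into open slabs. For a slab $\gamma$, let $S_\gamma$ be the set of boxes inside it. Let $\kappa(\gamma)$ be the largest number of boxes of $S_\gamma$ with disjoint projections on the last axis. The greedy algorithm for intervals repeatedly takes the lowest upper endpoint among the intervals lying strictly above the previously taken one. It finds $\kappa(\gamma)$ hyperplanes that stab $S_\gamma$, using $O(\kappa(\gamma)+1)$ range queries. Our invariant is that $\kappa(\gamma)\le2B$ for all slabs, and that $\kappa(\gamma)\ge B$ for all slabs whenever there is a cut.

The boxes meeting a cut are pierced by the $B$ points in which the cut meets the lines. By the invariant, the total number of these points is at most $\sum_\gamma\kappa(\gamma)\le\OPT$.

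Inside a slab $\gamma$, we round the input as in~\cite[Lemma~2.1]{BC25}. The sets $\Gamma_k$ and the greedy hyperplanes form a grid. Put two boxes of $S_\gamma$ in the same class if they meet the same grid hyperplanes. There are $b^{O(1)}$ classes, and one range query finds a representative of a class or shows that it is empty. Compute an $O(\alpha)$-approximate piercing set of the representatives, and replace each of its points $p$ by the at most $2^d$ grid points surrounding $p$.

The resulting points pierce $S_\gamma$. Indeed, if a representative contains $p$, then in each direction it meets one of the two grid hyperplanes next to $p$, and so does every box of its class. As $\sum_\gamma\OPT(S_\gamma)\le\OPT$, the whole solution has size $O(\alpha\cdot\OPT)$.

An update changes $S_\gamma$ for at most one slab, and changes $\kappa(\gamma)$ by at most 1. If $\kappa(\gamma)$ drops to $B-1$ and there is a cut, we remove a cut bounding $\gamma$. The merged slab has $B\le\kappa\le(B-1)+2B+1=3B$. If, after this, a slab has $2B+1\le\kappa\le3B$, we cut it at its $(B+1)$-th greedy hyperplane. The two parts have values $B$ and $\kappa-B-1\in[B,2B]$, so the invariant is restored. Finally, we recompute the solutions of the $O(1)$ affected slabs in $\OO(b^{O(1)})$ expected time.
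\end{proof}

\begin{theorem}\label{thm:dyn}
Let $d\ge2$ and $\delta\in(0,1)$ be constants. For a set of $n$ axis-aligned boxes in $\R^d$ under insertions and deletions, we can maintain a piercing set in $O(n^{O(\delta)})$ expected amortized time per update. The approximation ratio is $O(1/\delta)$ for $d=2$, and $O(\delta^{-(d-1)}\log\log\OPT)$ for $d\ge3$. The constants hidden in these ratios depend only on $d$.
\end{theorem}

\begin{proof}
Apply Fact~\ref{fact:bc} with $j=d-1$ and $b=\Theta(n^\delta)$, and rebuild everything whenever $n$ doubles or halves. Store each subset in the structure of Lemma~\ref{lem:dyn}. The piercing set is the union of their solutions.

By Fact~\ref{fact:bc}(i), the optima of the subsets in one group sum to at most $\OPT$. There are $O(\delta^{-(d-1)})$ groups, which gives the ratio. The expected amortized update time is $\OO(b^{O(1)})=O(n^{O(\delta)})$.
\end{proof}

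\section{Conclusion}

For rectangles, the piercing LP has a constant integrality gap, and repeated randomized rounding attains a constant ratio in near-linear time. Several questions remain:
\begin{itemize}
\item Can the $O(\log\log\OPT)$ ratio be improved for boxes in $\R^3$? Our analysis uses the plane in both Section~\ref{sec:struct} and Lemma~\ref{lem:count}.
\item Gy\'arf\'as and Lehel~\cite{GL85} asked whether $\OPT=O(\nu)$ for rectangles. By Theorem~\ref{thm:main}, this is equivalent to a constant integrality gap for the standard LP for unweighted independent set of rectangles. Can windows be used to bound that gap?
\item Is there a deterministic polynomial-time $O(1)$-approximation, or one with a small constant?
\item Can a constant ratio be maintained for rectangles with polylogarithmic update time?
\end{itemize}

\end{document}
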